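# Distributed MIS Needs $\log n/\log\log n$ Rounds at Every Fixed Girth

Claude

*Autonomous unpublished manuscript*

## Abstract

Khoury and Schild recently proved that randomized LOCAL algorithms need $\Omega(\log n/\log\log n)$ rounds to find a maximal independent set (MIS). Their hard graphs are built from cliques of polynomial size. We prove the same bound for graphs of any fixed girth. More generally, girth $g$ requires $\Omega(\log n/(g\log\log n))$ rounds, for $g$ up to a constant times $\sqrt{\log n/\log\log n}$, even when all degrees are nearly equal. The previous bound for triangle-free graphs was $\Omega(\sqrt{\log n/\log\log n})$.

We also give a matching algorithm. For every such $g\ge5$, the complexity of MIS on nearly regular graphs of girth at least $g$ is $\Theta(\log n/(g\log\log n))$. With arbitrary degrees and girth at least five, the method takes $O(\log n/\log\log\log n)$ rounds. The exact complexity on unrestricted graphs remains open.

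## 1 Introduction

The LOCAL model treats an $n$-vertex graph as a network. Vertices have distinct identifiers and private random bits, and in each round they exchange arbitrary messages with their neighbors. The algorithms of Luby [Lub86] and of Alon, Babai and Itai [ABI86] find an MIS in $O(\log n)$ rounds. Khoury and Schild [KS26] showed that $\Omega(\log n/\log\log n)$ rounds are necessary.

Their hard graphs contain cliques of size about $n^{1/4}$. We show that their theorem survives when all cycles below any fixed length are forbidden. Call a graph *nearly $\Delta$-regular* if every degree is within $\Delta^{0.99}$ of $\Delta$.

**Theorem 1.1 (Lower bound at every girth).** For every $\sigma\in(0,1]$ there are $c_\sigma>0$ and $n_\sigma$ with the following property. Let $n\ge n_\sigma$ and $3\le g\le c_\sigma\sqrt{\log n/\log\log n}$. There is a $\Delta=n^{\Theta(1/g)}$ such that any randomized LOCAL algorithm that finds an MIS with probability at least $\sigma$ on every nearly $\Delta$-regular $n$-vertex graph of girth at least $g$ needs at least
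$$c_\sigma\,\frac{\log n}{g\log\log n}$$
rounds. The algorithm may know $n$, $\Delta$ and $g$, and the identifiers may be the numbers in $[n]$.

The case $g=3$ implies the main theorem of [KS26]. For $g\ge5$, the factor $\log\log n$ is not a loss in the proof.

**Theorem 1.2 (Algorithms).** Suppose the graph has girth at least five and the vertices know $n$ and $\Delta$. With high probability, an MIS can be found

- **(a)** in $O(\log\Delta/\log\log\Delta)+\operatorname{poly}(\log\log n)$ rounds if the graph is nearly $\Delta$-regular;
- **(b)** in $O(\log\Delta/\log\log\log\Delta)+\operatorname{poly}(\log\log n)$ rounds if the maximum degree is at most $\Delta$.

A nearly $\Delta$-regular graph of girth $g$ has $\log\Delta=O(\log n/g)$ by the Moore bound, so the two theorems meet.

**Corollary 1.3 (Tight bound).** For an absolute constant $c>0$ and all $5\le g\le c\sqrt{\log n/\log\log n}$, the randomized complexity of MIS on nearly regular graphs of girth at least $g$ is $\Theta\big(\log n/(g\log\log n)\big)$.

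We do not close the gap on unrestricted graphs, where Theorem 1.1 has the same order as [KS26].

**The clique barrier.** The proof in [KS26] replaces each vertex of a high-girth *skeleton* by a clique. A clique outputs at most one vertex, so the proof can bound the entropy of a single label. A triangle-free block of polynomial size can output polynomially many vertices, with arbitrary correlations among them. The entropy of that output is far too large for the same argument.

**Removing the cliques.** We use sparse random blocks and account for information one vertex at a time. Conflicts are measured by a maximum-weight matching, so that no vertex is charged twice across one skeleton edge. We also use two kinds of skeleton edges, with very different densities, because no single density covers all cases of our argument.

**The density theorem.** Section 2.1 defines a random graph with parameter $\Lambda\approx\ln\Delta$ in which a typical MIS has $\Theta(s)$ vertices per block. A *radius-$r$ rule* chooses an independent set $I_v$ in each block by looking $r$ steps into the skeleton (Section 4.1).

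**Theorem 1.4 (Density bound).** For all sufficiently large $\Lambda$, every radius-$r$ rule satisfies
$$\mathbb E|I_v|\le 4200\,\frac{r\ln\Lambda}{\Lambda}\,s .$$

### 1.1 Related Work

Before [KS26], the randomized lower bounds were $\Omega(\sqrt{\log n/\log\log n})$ by Kuhn, Moscibroda and Wattenhofer [KMW16] and $\Omega(\min\{\log\Delta,\sqrt{\log n}\})$ by Khoury and Schild [KS25a]. Both concern line graphs, and the second shows that Theorem 1.2(b) needs a girth hypothesis. Balliu, Ghaffari, Kuhn and Olivetti [BGKO22] proved the first bound for trees. To our knowledge, this was the best lower bound at every girth $g\ge4$.

Our lower bound takes several ideas from [KS26]: the blown-up skeleton, shared views, short lists, and the classification of outputs by a critical radius. Lemma 5.1 is a pointwise form of their conditional edge-entropy inequality, which in turn draws on [BGH19]. Lemma 6.2 is a per-vertex counterpart of their branch-transfer lemma. The matching statistic and the two-color construction are new.

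The previous fastest algorithm at constant girth is also due to Khoury and Schild [KS25b]. It takes $O(\log\Delta/\log\log^*\Delta)+\operatorname{poly}(\log\log n)$ rounds at girth at least seven, and Theorem 1.2(b) improves both the time and the girth. Like theirs, our algorithm samples at increasing rates among vertices with no previously sampled neighbor. The reweighting we use comes from the nibble method [AKS81, Joh96]. The rate adjustments in Section 9.2 follow [Gha16, BCGS17].

### 1.2 Open Problems

**Problem 1.** *Is there an $O(\log n/\log\log n)$-round algorithm for all graphs?* Our algorithm relies on the absence of triangles and 4-cycles.

**Problem 2.** *What is the complexity at girth five with arbitrary degrees?* Our bounds differ by a factor of $\log\log n/\log\log\log n$.

## 2 Technical Overview

### 2.1 The Hard Instance

Fix a large integer $\Lambda$ and integers $3\le g\le\Lambda$ and $1\le r\le\Lambda/(1000\ln\Lambda)$. All thresholds and $o(1)$ terms in the lower bound are uniform in $g$ and $r$. Put
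$$d=e^\Lambda,\quad k=\lceil d^{6g}\rceil,\quad s=\frac{4\Lambda k}{d},\quad D_1=\Lambda^5,\quad D_2=\Lambda^{68},\quad \rho_i=\frac{d}{kD_i}.$$
Note that $\rho_is=4\Lambda/D_i$. The random graph $G$ is built as follows, with all edges chosen independently.

1. Take a skeleton $H$ with at most $d$ vertices and girth at least $2r+4$. Every vertex meets $D_1$ *red* edges (color 1) and $D_2$ *blue* edges (color 2). Appendix A constructs $H$.
2. Replace each skeleton vertex $v$ by a *block* $C_v$ of $k$ vertices. Join each pair inside a block with probability $d/k$.
3. For each skeleton edge $uv$ of color $i$, join each pair in $C_u\times C_v$ with probability $\rho_i$. Call this bipartite graph $G_{uv}$.

Let $G'$ be obtained from $G$ by deleting every vertex on a cycle of length less than $g$. Theorem 1.4 concerns $G$, and the hard input is $G'$.

### 2.2 The Density Argument

Follow the conditional probability that a vertex is selected as the view of its block grows. We sort selected vertices into $7r$ classes, according to when this probability first reaches $\Lambda^{-66}$ and how large it then is. At that radius, the vertices that may belong to the class form a short weighted list.

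Suppose a class contains $\tau s$ vertices per block in expectation. We estimate the heaviest matching between the lists of two adjacent blocks in two ways.

1. Its expected weight is $O(\tau s\ln\Lambda/D_i)$. Every matching edge is a conflict that must later be avoided. A listed vertex has little entropy left for this, and it must share that entropy among $D_i$ branches.
2. Its expected weight is $\Omega(\tau^2s\Lambda/D_i)$, up to a small error. Lists with small weights are long, and a union bound over all blue edges shows that they cannot avoid each other. Lists with large weights were very uncertain one step earlier, and we use independent copies of them across one red edge.

Together these give $\tau=O(\ln\Lambda/\Lambda)$.

### 2.3 The Algorithms

A sample of average degree $m$ supports $\Theta(\log m)$ Luby steps. Our algorithm does not wait for those steps to run. In the next round it draws another sample from the vertices with no sampled neighbor. Different samples are nonadjacent, so they can all be processed at the same time. With $m$ a power of $\log\Delta$, this gives $\Theta(\log\log\Delta)$ Luby steps per round.

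### 2.4 Outline

Section 3 derives Theorem 1.1 from Theorem 1.4. Sections 4–7 prove Theorem 1.4. Sections 8 and 9 prove Theorem 1.2 and can be read directly after Section 4.2.

## 3 From the Density Bound to the LOCAL Lower Bound

Fix a skeleton vertex $v$. For $S\subseteq V(G)$ put
$$\|S\|=|S\cap C_v|+\frac1{D_1}\sum_{uv\text{ red}}|S\cap C_u|+\frac1{D_2}\sum_{uv\text{ blue}}|S\cap C_u| .$$
The next lemma is proved in Appendix A.

**Lemma 3.1 (Typical instances).** With probability $1-o(1)$:

1. $G'$ is nearly $\Delta$-regular for $\Delta=\lfloor 3d\rfloor$;
2. no block contains an independent set of more than $s$ vertices;
3. every MIS $I$ of $G'$ has $\|I\|>s/100$.

*Proof of Theorem 1.1.* Put $\Lambda=\lfloor\ln n/(21g)\rfloor$ and $r=\lfloor\sigma\Lambda/(10^7\ln\Lambda)\rfloor$. For large $n$ we have $\Lambda\ge\sqrt{\ln n}\ge g$. Suppose an algorithm uses $T<c_\sigma\log n/(g\log\log n)$ rounds. If $c_\sigma$ is small enough, the bound on $g$ gives $T+g+3\le r$.

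Label each vertex of $G$ independently with a uniform identifier from $[n]$ and a random tape. Call $x$ a *candidate* if all of the following hold:

- $x$ lies in $G'$;
- the identifiers within distance $T+1$ of $x$ in $G'$ are distinct;
- the algorithm selects $x$ when run on $G'$ with ports ordered by identifier.

On a view that occurs in no legal input, let the algorithm select nothing. For each block, let $I_u$ be the set of candidates in $C_u$ with no candidate neighbor. Replace $I_u$ by $\emptyset$ if it has more than $s$ elements.

Candidacy is determined within distance $T+g+1$ in $G$, and distances in $G$ are at least distances in $H$. The definition refers only to the labeled graph. It therefore gives a radius-$r$ rule.

The graph $G$ has at most $d^{7g}\le n^{1/3}$ vertices, so its identifiers are distinct with probability $1-o(1)$. Suppose that they are, and that the conclusions of Lemma 3.1 hold. Pad $G'$ to $n$ vertices with a disjoint graph of girth at least $g$ and degrees in $\{\Delta-1,\Delta\}$, carrying the unused identifiers. Such a graph exists by (T3) below, after deleting one vertex if parity requires it.

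This input is legal and does not depend on the tapes. So with probability at least $\sigma$ the candidates form an MIS of $G'$, and then $\bigcup_uI_u$ is that MIS. By Lemma 3.1 and symmetry,
$$\frac{(\sigma-o(1))s}{100}\le \mathbb E\Big\|\bigcup_uI_u\Big\|=3\,\mathbb E|I_v|\le 12600\,\frac{r\ln\Lambda}{\Lambda}\,s\le\frac{\sigma s}{700}.$$
This is a contradiction. ∎

## 4 Preliminaries

### 4.1 Views and Rules

The *input* of a skeleton edge $uv$ is $G_{uv}$. The input of a block consists of its internal graph, i.i.d. labels on its vertices, and an auxiliary uniform variable $\omega_v\in[0,1]$. All inputs are independent.

The *view* $N_t(v)$ consists of the inputs of the blocks at skeleton distance less than $t$ from $v$, and of the skeleton edges meeting those blocks. Thus $N_0(v)$ is empty. The *shared view* of a skeleton edge is
$$F_t(uv)=\{G_{uv}\}\cup N_t(u)\cup N_t(v).$$
The relevant skeleton balls are trees, so the following hold for $0\le t<r$.

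- **(V1)** The inputs common to $N_{t+1}(u)$ and $N_{t+1}(v)$ are exactly $F_t(uv)$. These two views are therefore independent given $F_t(uv)$.
- **(V2)** As $u$ ranges over the neighbors of $v$, the sets $F_t(uv)\setminus N_t(v)$ are disjoint subsets of $N_{t+1}(v)$.

A **radius-$r$ rule** chooses $I_v\subseteq C_v$ as a function of $N_r(v)$, ignoring the variables $\omega$. We require that $|I_v|\le s$ and that $\bigcup_vI_v$ is independent in $G$ for all inputs. The rule must also be *symmetric*. This means that it is the same at every block and commutes with color-preserving isomorphisms of skeleton balls and with renaming vertices inside blocks.

### 4.2 Standard Tools

We write $\mathcal L$ for a law, $\mathbb H$ for entropy, $\mathbb I$ for mutual information and $\mathrm{KL}$ for relative entropy, all with natural logarithms. We use the joint convexity of $\mathrm{KL}$, Pinsker's inequality, Chernoff bounds, and the following results.

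- **(T1)** [BLM00] Let $Z\ge0$ be a function of independent variables. For each variable $e$, let $Z_e$ be a function of the other variables. If $0\le Z-Z_e\le w$ for all $e$ and $\sum_e(Z-Z_e)\le Z$, then $\Pr[Z\le\mathbb EZ-y]\le\exp(-y^2/(2w\,\mathbb EZ))$ for $y>0$.
- **(T2)** [McD89] If $Z$ depends on $M$ independent variables, each of which can change it by at most $c$, then $\Pr[|Z-\mathbb EZ|\ge y]\le2\exp(-2y^2/(Mc^2))$.
- **(T3)** [ES63; KS26, Lemma A.5] For $D,g\ge3$ and every even $N\ge D^g$, there is a $D$-regular graph on $N$ vertices with girth at least $g$.
- **(T4)** [Gha16, RG20, GHMN26] In any graph of maximum degree $\Delta$, an MIS can be found with high probability in $O(\log\Delta)+\operatorname{poly}(\log\log n)$ rounds.

### 4.3 Classes and Lists

Fix a radius-$r$ rule. For $x\in C_v$ put $\pi_x^t=\Pr[x\in I_v\mid N_t(v)]$. Define
$$\alpha_j=\Lambda^{-(2+2^j)}\qquad(0\le j\le6),$$
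so that $\alpha_0=\Lambda^{-3}$, $\alpha_6=\Lambda^{-66}$ and $\alpha_{j-1}^2/\alpha_j=\Lambda^{-2}$. *Band* $0$ is the interval $[\alpha_0,1]$, and band $j\ge1$ is $[\alpha_j,\alpha_{j-1})$.

A **class** is a pair $(t,j)$ with $1\le t\le r$ and $0\le j\le6$. For a fixed class, let $E_x$ be the event that $\pi_x^h<\alpha_6$ for all $h<t$ and that $\pi_x^t$ lies in band $j$. This event is determined by $N_t(v)$. Put
$$A_x=\mathbf 1_{E_x}\mathbf 1_{\{x\in I_v\}},\qquad f_v(x)=\mathbb E[A_x\mid N_t(v)]=\pi_x^t\,\mathbf 1_{E_x}.$$
We call $f_v$ the *list* of $v$. Its nonzero values lie in band $j$.

Write $|f|=\sum_xf(x)$. Since $|I_v|\le s$, we have $|f_v|\le s$. Put $h_v=|f_v|/s\in[0,1]$, and call $\tau=\mathbb Eh_v$ the *mass* of the class.

For nonnegative functions $f$ on $C_u$ and $f'$ on $C_v$, define
$$W(f,f')=\max_{M}\sum_{xy\in M}f(x)f'(y),$$
where $M$ ranges over the matchings of $G_{uv}$. Sections 5 and 6 concern one fixed class.

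## 5 Short Lists Contain Only Light Matchings

Let $A$ be a bit determined by $N_r(v)$. For a neighbor $u$ of $v$, define
$$K_h(A,u)=\mathrm{KL}\big(\mathcal L(A\mid F_h(uv))\,\|\,\mathcal L(A\mid N_h(v))\big),\qquad
J_t(A,u)=\mathbb E\Big[\sum_{h=t}^{r-1}K_h(A,u)\,\Big|\,F_t(uv)\Big].$$
The quantity $J_t(A,u)$ measures how much $A$ learns from the branch through $u$ beyond radius $t$.

**Lemma 5.1 (Branch information).** Let $0\le t\le r$.

**(a)** $\sum_{u\sim v}\mathbb EJ_t(A,u)\le\mathbb H(A\mid N_t(v))$.

**(b)** Let $A'$ be a bit determined by $N_r(u)$, and put
$$\Phi_t=\mathrm{KL}\big(\mathcal L(A,A'\mid F_t(uv))\,\|\,\mathcal L(A\mid N_t(v))\otimes\mathcal L(A'\mid N_t(u))\big).$$
Then $\Phi_t\le J_t(A,u)+J_t(A',v)$ almost surely.

*Proof.* (a) Fix $h$ and let $X_u=F_h(uv)\setminus N_h(v)$. Then $\mathbb EK_h(A,u)=\mathbb I(A;X_u\mid N_h(v))$. By (V2), the $X_u$ are independent of each other and of $N_h(v)$. Conditioning on other $X_{u'}$ can therefore only increase this mutual information. The chain rule gives
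$$\sum_u\mathbb EK_h(A,u)\le\mathbb H(A\mid N_h(v))-\mathbb H(A\mid N_{h+1}(v)).$$
Now sum over $h$.

(b) Write $F_h=F_h(uv)$. For $h<r$,
$$\Phi_h=K_h(A,u)+K_h(A',v)+\mathrm{KL}\big(\mathcal L(A,A'\mid F_h)\,\|\,\mathcal L(A\mid F_h)\otimes\mathcal L(A'\mid F_h)\big).$$
In the last term, the first argument is the conditional expectation of $\mathcal L(A,A'\mid F_{h+1})$ given $F_h$. By (V1), the second is the conditional expectation of $\mathcal L(A\mid N_{h+1}(v))\otimes\mathcal L(A'\mid N_{h+1}(u))$ given $F_h$. Joint convexity bounds this term by $\mathbb E[\Phi_{h+1}\mid F_h]$. Since $\Phi_r=0$, downward induction on $h$ proves the claim. ∎

If $A$ is defined symmetrically, all branches of one color contribute equally in (a). For an edge $uv$ of color $i$, this gives
$$\mathbb EJ_t(A,u)\le\mathbb H(A\mid N_t(v))/D_i. \tag{1}$$

**Lemma 5.2 (Neighboring masses).** For every skeleton edge $uv$, we have $\mathbb E[h_uh_v]\ge\tau^2-\Lambda^{-2}$.

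*Proof.* Apply Lemma 5.1(b) at radius $0$ to $A=\mathbf 1_{\{\omega_v\le h_v\}}$ and $A'=\mathbf 1_{\{\omega_u\le h_u\}}$. Both bits have mean $\tau$, and $\mathbb E[AA']=\mathbb E[h_uh_v]$. By convexity and (1), their joint law has relative entropy at most $2\ln2/D_i$ from the product of its marginals. Pinsker's inequality gives $|\mathbb E[AA']-\tau^2|\le D_i^{-1/2}\le\Lambda^{-2}$. ∎

**Proposition 5.3 (Light matchings).** For an edge $uv$ of color $i$,
$$\mathbb EW(f_u,f_v)\le 134\,\frac{s\tau\ln\Lambda}{D_i}.$$

*Proof.* Condition on $F_t(uv)$, which determines $f_u$, $f_v$ and $G_{uv}$. Let $xy$ be an edge with $x\in C_v$ and $y\in C_u$. The true law of $(A_x,A_y)$ gives probability zero to $(1,1)$, because the rule outputs an independent set. The product law in Lemma 5.1(b) gives it probability $f_v(x)f_u(y)$. Hence
$$f_v(x)f_u(y)\le-\ln\big(1-f_v(x)f_u(y)\big)\le\Phi_t\le J_t(A_x,u)+J_t(A_y,v).$$
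A matching uses each vertex at most once. Summing over its edges and applying (1) gives
$$\mathbb EW(f_u,f_v)\le\frac2{D_i}\sum_{x\in C_v}\mathbb H(A_x\mid N_t(v)).$$
A bit with mean $p$ has entropy at most $p\ln(e/p)$, and nonzero values of $f_v$ are at least $\Lambda^{-66}$. So the last sum is at most $67\,s\tau\ln\Lambda$. ∎

## 6 New Lists Contain Heavy Matchings

Put $\gamma_i=\rho_is^2/16=\Lambda s/(4D_i)$.

### 6.1 A Counting Lemma

An *$(\alpha,\beta)$-profile* on a block is a function $f$ with values in $\{0\}\cup[\alpha,\beta]$ and $|f|\le s$.

**Lemma 6.1 (Uniform matching bound).** Let $\Lambda^{-66}\le\alpha\le\beta\le1$ and $\rho_is/\alpha\le1/4$. Let $\Pi$ be a fixed nonempty graph with a homomorphism $\varphi$ to the color-$i$ subgraph of $H$. With probability at least $1-e^{-s}$,
$$\sum_{ab\in E(\Pi)}W(f_a,f_b)\ \ge\ \frac{\rho_i}{16}\sum_{ab\in E(\Pi)}|f_a||f_b|\ -\ 3\Lambda s\,\frac{\beta^2}{\alpha}\,|V(\Pi)|$$
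holds simultaneously for all families of $(\alpha,\beta)$-profiles $f_a$ on $C_{\varphi(a)}$ with pairwise disjoint supports.

*Proof.* Round each nonzero value down to a power of two, obtaining $\hat f_a\ge f_a/2$. Supports have size at most $L=s/\alpha$. On one block there are at most $(ek/L)^L\le d^L$ supports, and there are at most $d$ possible values. So there are at most $e^{2\Lambda L|V(\Pi)|}$ rounded families.

Fix one of them and let $Z=\sum_{ab}W(\hat f_a,\hat f_b)$. The rectangles $\operatorname{supp}f_a\times\operatorname{supp}f_b$ involve disjoint sets of potential edges. A pair in such a rectangle is an isolated edge of that rectangle with probability at least $\rho_i(1-2L\rho_i)\ge\rho_i/2$. The isolated edges form a matching, so
$$\mathbb EZ\ge\frac{\rho_i}{8}\sum_{ab}|f_a||f_b|.$$

Let $Z_e$ be the value of $Z$ with the potential edge $e$ removed. Fix optimal matchings. Then $Z-Z_e$ is at most the weight of $e$ if they use $e$, and is zero otherwise. So (T1) applies with $w=\beta^2$. Since $(\mathbb EZ/2+\lambda)^2\ge2\lambda\,\mathbb EZ$, it gives
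$$\Pr[Z\le\mathbb EZ/2-\lambda]\le e^{-\lambda/\beta^2}.$$
Take $\lambda=3\Lambda L\beta^2|V(\Pi)|$ and apply a union bound. The conclusion follows because $W$ is monotone in its arguments. ∎

### 6.2 Few Branches Predict a Listed Vertex

**Lemma 6.2 (Branch transfer).** Suppose $j=0$. For $x\in C_v$ and a red neighbor $u$ of $v$, put $p_x^u=\Pr[f_v(x)>0\mid F_{t-1}(uv)]$. Then
$$\mathbb E\big[f_v(x)\,\mathbf 1\{p^u_x>\Lambda^{-12}\}\big]\le\frac{2}{D_1}\,\mathbb Ef_v(x).$$

*Proof.* Let $Y=N_{t-1}(v)$ and $p=\Pr[f_v(x)>0\mid Y]$. The event $E_x$ requires $\pi_x^{t-1}<\Lambda^{-66}$, so $\mathbb E[f_v(x)\mid Y]\le\Lambda^{-66}$. Nonzero values of $f_v$ are at least $\Lambda^{-3}$. Therefore
$$p\le\Lambda^3\,\mathbb E[f_v(x)\mid Y]\le\Lambda^{-63},\qquad \mathbb Ep^2\le\Lambda^{-60}\,\mathbb Ef_v(x).$$

Let $X$ count the red neighbors $u$ with $p_x^u>\Lambda^{-12}$. Given $Y$, these $D_1$ events are independent by (V2). Each has probability at most $\Lambda^{12}p$ by Markov's inequality. Using $X\le1+\binom X2$ and $f_v(x)\le1$, we get
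$$\mathbb E[f_v(x)X]\le\mathbb Ef_v(x)+D_1^2\Lambda^{24}\,\mathbb Ep^2\le2\,\mathbb Ef_v(x).$$
By symmetry, the red neighbors contribute equally to the left side. ∎

### 6.3 The Two Colors

**Proposition 6.3 (Heavy matchings).** Let $i=1$ if $j=0$, and let $i=2$ otherwise. For an edge $uv$ of color $i$,
$$\mathbb EW(f_u,f_v)\ge\gamma_i\,(\tau^2-30\Lambda^{-2}).$$

*Proof.* **Bands $j\ge1$.** Apply Lemma 6.1 with $\Pi$ the whole blue subgraph, $\alpha=\alpha_j$ and $\beta=\alpha_{j-1}$. Its hypothesis holds because $\rho_2s/\alpha\le4/\Lambda$. The conclusion covers all families, so it covers the lists $(f_v)$.

The blue subgraph has $D_2/2$ edges per vertex, so the error per edge is $6s/(\Lambda D_2)=24\gamma_2\Lambda^{-2}$. On the exceptional event we use $W\ge0\ge\gamma_2(h_uh_v-1)$. Taking expectations and using symmetry gives
$$\mathbb EW(f_u,f_v)\ge\gamma_2\big(\mathbb E[h_uh_v]-24\Lambda^{-2}-e^{-s}\big).$$
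Lemma 5.2 completes this case.

**Band $0$.** Let $F=F_{t-1}(uv)$ and $Q=\Lambda^{10}$. Given $F$, draw $Q$ copies $f_u^a$ of $f_u$ and $Q$ copies $f_v^b$ of $f_v$, all conditionally independent. By (V1), each triple $(G_{uv},f_u^a,f_v^b)$ has the law of $(G_{uv},f_u,f_v)$.

Trim the copies by giving weight zero to every vertex that lies in two or more supports. Denote the results by $\tilde f_u^a$ and $\tilde f_v^b$. By Lemma 6.2, the expected weight removed from one copy on the $v$ side is at most
$$\sum_{x\in C_v}\mathbb E\big[f_v(x)\min\{1,Qp_x^u\}\big]\le Q\Lambda^{-12}s+\frac{2s}{D_1}\le2\Lambda^{-2}s.$$
The same holds on the $u$ side. Since every copy has total weight at most $s$,
$$\mathbb E\big[|\tilde f_u^a|\,|\tilde f_v^b|\big]\ge s^2\big(\mathbb E[h_uh_v]-4\Lambda^{-2}\big).$$

Apply Lemma 6.1 to the trimmed copies, with $\Pi=K_{Q,Q}$ mapped onto $uv$, $\alpha=\Lambda^{-3}$ and $\beta=1$. Again $\rho_1s/\alpha=4/\Lambda$. The error per edge of $\Pi$ is $6s\Lambda^4/Q=24\gamma_1\Lambda^{-2}$. Trimming can only decrease $W$. Averaging over the $Q^2$ pairs and taking expectations gives
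$$\mathbb EW(f_u,f_v)\ge\gamma_1\big(\mathbb E[h_uh_v]-28\Lambda^{-2}-e^{-s}\big).$$
Lemma 5.2 completes the proof. ∎

## 7 Proof of the Density Bound

*Proof of Theorem 1.4.* By Propositions 5.3 and 6.3, the mass of every class satisfies
$$\tau^2\le536\,\frac{\tau\ln\Lambda}{\Lambda}+\frac{30}{\Lambda^2}.$$
Hence $\tau\le600\ln\Lambda/\Lambda$.

Symmetry inside a block gives $\pi_x^0\le s/k<\alpha_6$, while $\pi_x^r=1$ whenever $x\in I_v$. So each selected vertex has $A_x=1$ for exactly one class. Thus $\mathbb E|I_v|$ is $s$ times the total mass of the $7r$ classes. ∎

## 8 Pipelining Luby Steps

From now on, $G=(V,E)$ is any graph with at most $n$ vertices, girth at least five and maximum degree at most $2\Delta$. We assume that $n$ is large and that $\ln\Delta\ge(\ln\ln n)^5$. Put
$$m=\lfloor(\ln\Delta)^{1/4}\rfloor,\qquad\kappa=\lfloor\log_4m\rfloor-1 .$$

Write $\Gamma(v)$ and $\Gamma[v]$ for open and closed neighborhoods. The girth hypothesis enters through one fact:

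**(G)** The sets $\Gamma[u]\setminus\{v\}$, for $u\in\Gamma(v)$, are pairwise disjoint.

The *load* of a function $p\ge0$ at $v$ is $\ell_p(v)=\sum_{u\in\Gamma(v)}p(u)$. Every high-probability statement below fails with probability $n^{-\omega(1)}$. We use polynomially many of them and assume at each step that the earlier ones hold.

### 8.1 Thinning Preserves Loads

Let $X$ contain each vertex $z$ independently with probability $q(z)$. Put $\theta(u)=\Pr[\Gamma[u]\cap X=\emptyset]$. To *thin* a weight function $w$ by $X$ is to replace it with
$$w'(u)=\frac{w(u)}{\theta(u)}\,\mathbf 1\{\Gamma[u]\cap X=\emptyset\}.$$
This takes $O(1)$ rounds, and $w'$ vanishes on $\Gamma[X]$.

**Lemma 8.1 (Thinning).** Suppose that $q\le\Delta^{-0.09}$, $w/\theta\le\Delta^{-0.09}$ and $\ell_w\le\Delta^{0.01}$ everywhere. With high probability, every $v\notin X$ has $\ell_{w'}(v)=\ell_w(v)\pm2\Delta^{-0.035}$.

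*Proof.* Condition on $v\notin X$. By (G), $\ell_{w'}(v)$ is a sum of independent terms in $[0,\Delta^{-0.09}]$. Its mean is $\ell_w(v)/(1-q(v))=\ell_w(v)\pm O(\Delta^{-0.08})$. By Chernoff's bound, a deviation of $\Delta^{-0.035}$ has probability $\exp(-\Omega(\Delta^{0.01}))$. ∎

### 8.2 Executing a Schedule

A **schedule** is a sequence $p_1,\dots,p_B:V\to[0,e^m/\Delta]$ with $B\le m$ such that
$$p_b(u)>0\quad\Longrightarrow\quad\ell_{p_b}(u)\le1.05\ \text{ and }\ \sum_{a<b}\ell_{p_a}(u)\le2m .$$
Its *total load* at $u$ is $A(u)=\sum_b\ell_{p_b}(u)$.

**Proposition 8.2 (Pipelining).** Fix a schedule, with each vertex knowing its own values, and a set $S\subseteq V$. In $O(B+\kappa)$ rounds one can compute a set $I$ with the following properties, with high probability. The set $I$ is independent, and every $v\notin I$ satisfies
$$\big|(\Gamma(v)\cap S)\setminus\Gamma[I]\big|=\sum_{u\in\Gamma(v)\cap S}e^{-\kappa A(u)/4}\ \pm\ \Delta^{0.98}.$$

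*Proof.* **The algorithm.** Each vertex $u$ draws independent uniform variables $\xi_{b,i}(u)\in[0,1]$, for $b\le B$ and $i\le\kappa$.

1. Put each vertex in a set $P$ independently with probability $\Delta^{-0.9}$. Initialize $w_b=\Delta^{0.9}p_b\mathbf 1_P$ for all $b$.
2. For $b=1,\dots,B$ in turn, let $X_b$ contain those $u$ with $\xi_{b,i}(u)<4^iw_b(u)$ for some $i$. Thin every $w_c$ with $c>b$ by $X_b$.
3. For all $b$ in parallel, start from $w_{b,1}=w_b$ and do the following for $i=1,\dots,\kappa$.
   - Let $Y_{b,i}=\{u:\xi_{b,i}(u)<w_{b,i}(u)\}$.
   - A vertex $z\in Y_{b,i}$ with no neighbor in $Y_{b,i}$ joins $I_{b,i}$ with probability $\big(4\prod_{z'\in\Gamma(z)}(1-w_{b,i}(z'))\big)^{-1}$, using a fresh coin.
   - Thin $w_{b,i}$ by $Y_{b,i}$ to obtain $w_{b,i+1}$.

Output $I=\bigcup I_{b,i}$. Step 2 takes $O(B)$ rounds and Step 3 takes $O(\kappa)$ rounds.

**Loads.** By Chernoff's bound, every vertex has at most $3\Delta^{0.1}$ neighbors in $P$, and initially $\ell_{w_b}=\ell_{p_b}\pm\Delta^{-0.04}$ everywhere. We claim that every weight function $w$ derived from $p_b$ satisfies:

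- **(i)** $w\le\Delta^{-0.1+o(1)}$;
- **(ii)** $\ell_w(v)=\ell_{p_b}(v)\pm\Delta^{-0.03}$, unless $v$ lies in a set by which $w$ was thinned, in which case $w$ vanishes on $\Gamma[v]$.

We use induction on the number of thinnings. Consider a vertex $u$ that still has positive weight.

The set $X_a$ has sampling probabilities at most $4^{\kappa+1}w_a\le mw_a$. So thinning by $X_a$ multiplies the weight of $u$ by at most $\exp\big(2m(\ell_{p_a}(u)+2\Delta^{-0.03})\big)$. By the definition of a schedule, the product of these factors over $a<b$ is at most $e^{5m^2}=\Delta^{o(1)}$.

In Step 3, the total weight on $\Gamma[u]$ is at most $1.1$, so $\theta(u)\ge1/4$. Hence $w_{b,i}\le4^{i-1}w_b$, and the coin probabilities are at most one.

These bounds prove (i). Also $\ell_{p_b}\le2e^m=\Delta^{o(1)}$, so Lemma 8.1 applies to each thinning. For $X_b$ we apply it conditionally on $P$ and the variables with first index less than $b$. For $Y_{b,i}$ we also condition on $\xi_{b,1},\dots,\xi_{b,i-1}$. Each function is thinned at most $B+\kappa$ times, which proves (ii).

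**Independence.** Each $I_{b,i}$ is independent by construction. For $i'>i$, the set $Y_{b,i'}$ avoids $\Gamma[Y_{b,i}]$. We also have $Y_{b,i}\subseteq X_b$, and $X_c$ avoids $\Gamma[X_b]$ for $c>b$. So $I$ is independent.

**Survivors.** Expose the steps $(b,i)$ in lexicographic order. Given $P$ and the earlier steps, $w=w_{b,i}$ is fixed and $\Pr[z\in I_{b,i}]=w(z)/4$.

Fix $v$ and a neighbor $u\notin P$. Since $w(u)=0$, fact (G) shows that the events $\{z\in I_{b,i}\}$ for $z\in\Gamma(u)$ are independent. By (i) and (ii), the probability that $u$ has no neighbor in $I_{b,i}\setminus\{v\}$ is
$$e^{-\ell_{p_b}(u)/4}\pm O(\Delta^{-0.03}). \tag{2}$$

Define a weighted count $Z$ of the vertices $u\in(\Gamma(v)\cap S)\setminus P$ that so far have no selected neighbor other than $v$. The weight of $u$ is the product of $e^{-\ell_{p_b}(u)/4}$ over all steps $(b,i)$ not yet exposed. By (2), each step changes $Z$ by $\pm O(\Delta^{0.97})$ in conditional expectation.

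The new value of $Z$ depends on the current-step randomness of $O(\Delta^{1.2})$ vertices, namely those reached from $\Gamma(v)$ by one or two steps into $P$. Changing the randomness of one vertex changes $I_{b,i}$ at $O(\Delta^{0.1})$ vertices. Each of these, other than $v$, has at most one neighbor in $\Gamma(v)$. So (T2) puts the new value within $\Delta^{0.8}$ of its conditional mean with high probability.

Initially, $Z$ is the sum in the statement with the vertices of $P$ omitted. At the end, if $v\notin I$, it is the count in the statement with the vertices of $P$ omitted. The total discrepancy is $O(B\kappa\Delta^{0.97}+\Delta^{0.1})\le\Delta^{0.98}$. ∎

## 9 Proof of the Upper Bounds

Both algorithms run in stages. A stage selects an independent set, deletes it together with its neighbors, and lowers $\Delta$. Let $\Delta_0$ be the initial value. We stop when
$$\ln\Delta<\max\{\sqrt{\ln\Delta_0},\,(\ln\ln n)^5\}$$
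and finish with (T4), at a cost of $O(\sqrt{\log\Delta_0})+\operatorname{poly}(\log\log n)$ rounds. Until then, $\kappa=\Theta(\log\log\Delta_0)$.

### 9.1 Nearly Regular Graphs

*Proof of Theorem 1.2(a).* Let $\varepsilon=\Delta^{-0.01}$, so that all degrees are $(1\pm\varepsilon)\Delta$. Use the schedule $p_1=\dots=p_m\equiv1/\Delta$, whose total load is $(1\pm\varepsilon)m$ everywhere. Put $\Delta'=\Delta e^{-\kappa m/4}$.

By Proposition 8.2 with $S=V$, every remaining vertex has degree $(1\pm\kappa m\varepsilon)\Delta'$. Moreover,
$$\kappa m\varepsilon\le\varepsilon e^{\kappa m/400}=(\Delta')^{-0.01}.$$
So the remaining graph is nearly $\Delta'$-regular. Each stage takes $O(m)$ rounds and lowers $\ln\Delta$ by $\kappa m/4$. The stages take $O(\log\Delta_0/\log\log\Delta_0)$ rounds in total. ∎

### 9.2 Arbitrary Degrees

**Lemma 9.1 (Finding a schedule).** Suppose the maximum degree is at most $\Delta$. In $O(m/\ln\kappa)$ rounds one can compute a schedule of length $O(m/\ln\kappa)$ such that $U=\{u:A(u)<4m/\kappa\}$ induces maximum degree at most $2\Delta e^{-m}$.

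*Proof.* Put
$$K=\kappa^{1/3},\qquad M=\frac{4K^2m}{\kappa},\qquad B_0=\Big\lceil \frac m{\ln K}\Big\rceil+6M,\qquad B=\lceil4B_0\rceil.$$
For large $\Delta$, we have $K\ge4$ and $B=O(m/\ln\kappa)\le m$.

Each vertex has a rate, initially $q_1=1/\Delta$. In step $b$, a vertex is *active* if its load from $p_1,\dots,p_{b-1}$ totals less than $4m/\kappa$. Let $\delta_b(v)$ be the sum of $q_b$ over the active neighbors of $v$. An active vertex is *light* if $\delta_b(v)\le1$, and *heavy* otherwise.

- A light vertex sets $p_b=q_b$ and $q_{b+1}=\min\{Kq_b,\,e^m/\Delta\}$.
- A heavy vertex sets $p_b=0$ and $q_{b+1}=q_b/K$.
- An inactive vertex sets $p_b=0$.

This is a schedule, and the vertices of $U$ are active throughout.

Fix $v\in U$. Call step $b$ *productive* if $\ell_{p_b}(v)\ge K^{-2}$. There are at most $M$ productive steps. We always have $\delta_{b+1}(v)\le K\delta_b(v)$. In an unproductive step,
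$$\delta_{b+1}(v)\le\frac{1+\delta_b(v)}K\le K^{-1/2}\max\{1,\delta_b(v)\}.$$

Consider the integer $\lceil2\log_K\max\{1,\delta_b(v)\}\rceil$. It starts at zero and is positive exactly when $v$ is heavy. It rises by at most two in a productive step. In an unproductive step it falls if positive, and otherwise stays zero. Hence $v$ is heavy in at most $3M$ steps.

Each heavy step divides the rate of $v$ by $K$. So $v$ is light with rate below the cap $e^m/\Delta$ in at most $\lceil m/\ln K\rceil+3M$ steps. In all but $B_0\le B/4$ steps, it is therefore light and at the cap.

Each neighbor of $v$ in $U$ is thus at the cap in at least $B/2$ steps in which $v$ is light. Summing $\delta_b(v)\le1$ over the light steps gives
$$|\Gamma(v)\cap U|\cdot\frac B2\cdot\frac{e^m}{\Delta}\le B,$$
which is the claimed degree bound. ∎

*Proof of Theorem 1.2(b).* Execute this schedule using Proposition 8.2 with $S=V\setminus U$. Afterwards, every remaining vertex has at most $\Delta e^{-m}+\Delta^{0.98}\le2\Delta e^{-m}$ remaining neighbors outside $U$.

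Next, mark each remaining vertex of $U$ with probability $e^m/(4\Delta)$, and select the marked vertices with no marked neighbor. By Lemma 9.1, each remaining vertex of $U$ is selected with probability at least $e^m/(8\Delta)$.

Suppose $v$ has at least $\Delta e^{-m/2}/2$ remaining neighbors in $U$. Then $v\notin U$, so by (G) these neighbors are selected independently. The probability that $v$ survives is at most $\exp(-e^{m/2}/16)=n^{-\omega(1)}$.

The new maximum degree is therefore at most $\Delta e^{-m/2}$. Each stage lowers $\ln\Delta$ by $m/2$ in $O(m/\ln\kappa)$ rounds. The stages take $O(\log\Delta_0/\log\log\log\Delta_0)$ rounds in total. ∎

## A Details of the Hard Instance

### A.1 The Skeleton

Let $D=D_1+D_2$. Take a $D$-regular graph of girth at least $2r+4$ from (T3) and pass to its bipartite double cover. The cover has at most $4D^{2r+4}\le e^{0.14\Lambda+O(\ln\Lambda)}\le d$ vertices, and its girth is no smaller. By König's theorem, its edges split into $D$ perfect matchings. Color $D_1$ of them red and the rest blue.

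### A.2 Proof of Lemma 3.1

Call a cycle *short* if its length is less than $g$. The expected number of $h$-vertex paths starting at a given vertex is at most $(3d)^{h-1}$. Any given pair is an edge with probability at most $d/k$.

**Part 1.** Every degree in $G$ has mean $3d\pm1$. Chernoff's bound and a union bound over at most $d^{7g}$ vertices put all degrees within $d^{0.9}$ of their mean, with probability $1-o(1)$.

Suppose two distinct short cycles lie within distance two of each other. Then $G$ contains a theta graph, a dumbbell or a figure-eight on at most $2g$ vertices. Each of these is a path with two additional edges among its vertices. The expected number of such subgraphs is at most
$$dk\cdot(2g)^5(3d)^{2g}(d/k)^2=o(1).$$
If there are none, the deleted neighbors of any vertex all lie on one short cycle. Each degree then drops by at most $g$, so $G'$ is nearly $\Delta$-regular.

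**Part 2.** Let $s'=\lceil s\rceil$. The expected number of independent $s'$-sets in a block is at most
$$\Big(\frac{ek}{s'}\Big)^{s'}\exp\Big(-\frac{d\,s'(s'-1)}{2k}\Big)\le e^{s'(1-\Lambda)}\le e^{-s}.$$
Take a union bound over at most $d$ blocks.

**Part 3.** A given vertex lies on a short cycle with probability at most $g(3d)^gd/k\le d^{-2}$. So with probability $1-o(1)$, at most $k/d$ vertices of $C_v$ are deleted.

Fix a set $S$ contained in $C_v$ and the adjacent blocks, with $\|S\|\le s/100$. A vertex of $C_v\setminus S$ has no neighbor in $S$ with probability at least $\exp(-2d\|S\|/k)\ge d^{-0.1}$. These events are independent, and $|C_v\setminus S|\ge k/2$. Hence at least $kd^{-0.1}/4$ of them occur, except with probability $\exp(-kd^{-0.1}/16)$.

Every such $S$ has at most $D_2s$ elements, chosen from at most $2D_2k$ vertices. The number of choices is at most $(2ek/s)^{D_2s}\le\exp(4\Lambda^{70}k/d)$. With probability $1-o(1)$, every such $S$ therefore leaves more than $k/d$ vertices of $C_v$ neither selected nor dominated. At least one of them lies in $G'$, so no MIS of $G'$ has $\|I\|\le s/100$. ∎
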